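\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{defi}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title[Jacobians isogenous to a power of an elliptic curve]{Riemann surfaces whose Jacobian is isogenous\\ to a power of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Riemann surfaces, Jacobians, isogeny decompositions, Mumford curves}
\subjclass[2020]{14H40, 14K02, 14G22, 11G05}

\begin{abstract}
Ekedahl and Serre asked whether a compact Riemann surface whose Jacobian is isogenous to a product of elliptic curves has bounded genus. We answer this for the powers of almost every elliptic curve over $\Q$. There is an absolute constant $C$ such that, for a set of such curves $E$ of density one, $E^g$ is not isogenous to the Jacobian of any complex curve when $g>C$. Nothing is assumed about the automorphisms of the curve, its field of definition or the degree of the isogeny. The proof compares the $p$-adic periods of the Galois conjugates of the curve at two primes of multiplicative reduction.
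\end{abstract}
\maketitle

\section{Introduction and statement of the results}

A finite group acting on a compact Riemann surface $S$ splits the Jacobian $JS$ up to isogeny \cite{LR}, sometimes into elliptic curves. For instance, Carocca, Reyes-Carocca and Rodr\'iguez \cite{CRR} describe a family of genus five with quaternion group action whose Jacobians are isogenous to $E_1\times E_2^4$. Ekedahl and Serre \cite{ES} asked in 1993 how far this can go: is the genus of a surface with completely decomposable Jacobian bounded? Group actions and modular curves supply many examples \cite{ES,PR}, the largest known genus being $1777$ \cite{Au}.

The question is open even when $JS\sim E^g$ for one given elliptic curve $E$ over a number field. If instead $j(E)$ is transcendental, then $JS$ moves along a Shimura curve, and Lu and Zuo \cite{LZ} proved that $g\leqslant 11$; see \cite{Ch} for recent work on arbitrary Shimura curves. For algebraic $j(E)$ there is no family to work with. The genus bounds available in that case \cite{Ku,CLZ} rest on the Sato--Tate distribution and depend on the field over which the curve and the isogeny are defined. As the degree of this field is not controlled, they do not bound the genus of complex curves.

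In this article we obtain a bound which is free of such restrictions.

\subsection{Powers of an elliptic curve}
Let $E$ be an elliptic curve without complex multiplication over a number field $F$. By Serre \cite{Se}, the image of $\mathrm{Gal}(\bar\Q/F)$ in $\mathrm{Aut}(E_{\mathrm{tors}})\cong\mathrm{GL}(2,\hat\Z)$ has finite index, which we call the \emph{index} of $E$. For $F=\Q$ the index is at least two, and $E$ is a \emph{Serre curve} if it equals two.

\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let $E$ be a Serre curve such that the denominator of $j(E)$ has at least two distinct prime factors, one of them greater than $C$. If $S$ is a compact Riemann surface of genus $g$ with $JS\sim E^g$, then $g\leqslant C$.
\end{theo}

\begin{coro}\label{dens}
The conclusion of Theorem \ref{main} holds for a set of elliptic curves over $\Q$ of density one, when they are ordered by height. It also holds for $y^2+xy=x^3+\ell$ for every sufficiently large prime $\ell$.
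\end{coro}

Over arbitrary number fields we prove the following.

\begin{theo}\label{general}
For each $I\geqslant1$ there is a constant $C(I)$ with the following property. Let $E$ be an elliptic curve of index at most $I$ over a number field. Assume that there are more than $I$ primes $p>C(I)$ such that $j(E)$ is not integral at some place above $p$. If $S$ is a compact Riemann surface of genus $g$ with $JS\sim E^g$, then $g\leqslant C(I)$.
\end{theo}

These results do not settle the whole question of Ekedahl and Serre. They say nothing about elliptic curves with integral $j$-invariant, nor about products of non-isogenous curves, and we have not made the constants explicit.

\subsection{Periods of Mumford curves}
At a place where $j(E)$ is not integral, $S$ becomes a Mumford curve. Such a curve $X$ has a stable dual graph $\Gamma$ and a multiplicative period pairing $\langle\,,\rangle$ on $\Lambda=H_1(\Gamma,\Z)$.

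Each oriented edge of $\Gamma$ defines a linear functional on $\Lambda$, which is zero exactly when the edge is a bridge. A graph $\Gamma'$ with an identification $H_1(\Gamma',\Z)=\Lambda$ is \emph{compatible} with $\Gamma$ if both graphs have the same set of nonzero edge functionals. The \emph{essential valence} of a vertex is the number of half-edges at it which do not belong to bridges.

\begin{defi}
Let $\Delta\geqslant3$. A Mumford curve $X$ over $\C_p$ of genus $g\geqslant2$ \emph{satisfies $(*_\Delta)$} if there is a graph $\Gamma'$ compatible with $\Gamma$ such that:
\begin{enumerate}
\item all vertices of $\Gamma$ and $\Gamma'$ have essential valence at most $\Delta$;
\item $\langle c,\gamma\rangle=1$ whenever $c,\gamma\in\Lambda$ have disjoint supports both in $\Gamma$ and in $\Gamma'$.
\end{enumerate}
\end{defi}

\begin{theo}\label{local}
For each $\Delta$ there is a constant $C'(\Delta)$ such that, if $p>C'(\Delta)$, every Mumford curve over $\C_p$ satisfying $(*_\Delta)$ has genus at most $C'(\Delta)$.
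\end{theo}

The link with elliptic curves is as follows. Let $\iota:\bar\Q\to\C_p$ be an embedding with $|\iota j(E)|>1$. A Tate uniformization $E(\C_p)\cong\C_p^*/q^\Z$ gives, through the valuation, a surjection $\tau_\iota:E_{\mathrm{tors}}\to\Q/\Z$.

\begin{prop}\label{transfer}
For each $I$ there is a $\Delta$ with the following property. Let $E$ have index at most $I$, and let $\iota,\iota'$ be embeddings as above for two distinct primes $p,p'$. Assume that $\tau_\iota$ and $\tau_{\iota'}$ are conjugate under $\mathrm{Gal}(\bar\Q/F)$. If $JS\sim E^g$ with $g\geqslant2$, then there is a Mumford curve of genus $g$ over $\C_p$ satisfying $(*_\Delta)$.
\end{prop}

\subsection{Coverings of annuli}
We write $\log$ for the logarithm to base $p$. A \emph{strip} in $X$ is a finite morphism $\varphi:W\to A$ from a connected open subset of the Berkovich curve $X^{\an}$ onto an open annulus $A=\{R_1<|T|<R_2\}$. The \emph{level} of a point of $W$ is the value of $-\log|\varphi|$ there. The \emph{spine} is the preimage of the skeleton of $A$. The connected components of its complement in $W$ are the \emph{side components}; the level is constant on each of them. A level is \emph{active} if it contains a point where the spine has valence at least three, or a side component with at least two ends.

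Theorem \ref{local} follows at once from the next two propositions.

\begin{prop}\label{long}
For each $\Delta$ there is a $d_0$ with the following property. Given $n$, if $X$ satisfies $(*_\Delta)$, $p>d_0$ and $g$ is large in terms of $\Delta$ and $n$, then $X$ contains a strip of degree at most $d_0$ with at least $n$ active levels.
\end{prop}

\begin{prop}\label{short}
For each $\Delta$ and $d$ there is an $n(d)$ with the following property. If $X$ satisfies $(*_\Delta)$ and $p>d$, then every strip in $X$ of degree at most $d$ has fewer than $n(d)$ active levels.
\end{prop}

The use of all Galois conjugates of a hypothetical Jacobian goes back to the work on abelian varieties isogenous to no Jacobian \cite{Ts,MZ}. Other borrowed ideas are indicated where they occur.

Section \ref{pre} contains the background. The remaining sections contain the proofs.

\section{Preliminaries}\label{pre}

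\subsection{Graphs}\label{graphs}
Graphs may have loops and multiple edges. A \emph{cycle} is an embedded circle; once oriented, it is an element of $\Lambda$. A \emph{bond} is a minimal edge cut. It divides a connected component into two connected \emph{sides}. Equivalently, it is a minimal set of edges with linearly dependent functionals.

Cycles are the primitive elements of $\Lambda$ on which a minimal set of edge functionals is nonzero. Hence compatible graphs have the same cycles, and the same pairs of edge-disjoint cycles. They need not have the same pairs of disjoint cycles. For each subgraph $H\subset\Gamma$ there is a subgraph $H'\subset\Gamma'$ with $H_1(H')=H_1(H)$, namely the union of the edges whose functionals do not vanish on $H_1(H)$. Indeed, $H_1(H)$ is the common kernel of the edge functionals vanishing on it.

The following lemma is part of the Torelli theorem for graphs \cite{CV}.

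\begin{lemm}\label{torelli}
Let $\Gamma,\Gamma'$ be metric graphs with the same homology $\Lambda$. If their forms $\sum_e\ell_e\,e^2$ are proportional, where $\ell_e$ is the length of $e$, then they are compatible.
\end{lemm}

\begin{proof}
The edge functionals are totally unimodular, so the hyperplanes $e=n$, $n\in\Z$, cut $\Lambda\otimes\mathbb{R}$ into lattice polytopes $\{n_e\leqslant e\leqslant n_e+1\}$. The function $\sum\ell_e(e-n_e)(e-n_e-1)$ is non-negative on $\Lambda$ and vanishes exactly at the lattice points of such a polytope. Thus these polytopes are the Delaunay cells of the form. They determine the hyperplanes, and hence the nonzero functionals up to sign.
\end{proof}

\subsection{Analytic functions}
We refer to \cite{BPR,ABBR}. Let $X$ be a Mumford curve over $\C_p$, and regard $\Gamma$ as the minimal skeleton of $X^{\an}$. The directions at a point $x$ of type 2 are the closed points of a projective line over $\bar{\mathbb{F}}_p$. A nonconstant analytic function $f$ is an open map to the Berkovich line. At $x$ it induces a rational map of degree $m_x$ between the lines of directions. The ramification index at a direction is its \emph{multiplicity}, and is the factor by which $f$ dilates distances in that direction. We use the argument principle: on an open set with finitely many annular ends, the number of zeros of $f$ is the sum of the outward slopes of $\log|f|$ at the ends.

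A \emph{multivalued unit} is a section $v$ of the sheaf $\mathcal{O}^*/\C_p^*$. Suppose that $v$ is nowhere locally constant. Its \emph{depth} $\rho_v(x)$ is the distance from $v(x)$ to the segment $(0,\infty)$, which does not depend on the branch. If $v(x)$ is the disc of centre $\alpha$ and radius $R\leqslant|\alpha|$, then $\rho_v(x)=\log(|\alpha|/R)$. The depth is lower semicontinuous, and piecewise linear on segments. Since $v$ is open, it has the following properties.
\begin{enumerate}
\item[(D1)] $\rho_v(x)>0$ if and only if $|v|$ is constant near $x$. A branch of positive depth on a connected set takes its values in one residue class.
\item[(D2)] If $\rho_v>0$ on a relatively compact open set with nonempty boundary, then at each point of this set $\rho_v$ is strictly larger than its minimum on the boundary.
\item[(D3)] Let $x$ be of type 2 with $\rho_v(x)>0$, let $v(x)$ be the disc of centre $\alpha$ and radius $|t|$, and let $w$ be the reduction of $(v-\alpha)/t$ at $x$. The slope of $\rho_v$ at a pole of $w$ of order $m$ is $-m$. In any other direction it is the ramification index of $w$.
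\end{enumerate}

\subsection{Periods}
We refer to \cite{MD,FP,BR}. The Jacobian of $X$ is $\mathrm{Hom}(\Lambda,\C_p^*)/\Lambda$, where $\Lambda$ is embedded by the period pairing. The principally polarized Jacobian determines $(\Lambda,\langle\,,\rangle)$, and
$$-\log|\langle c,\gamma\rangle|=\textstyle\sum_e\ell_e\,e(c)e(\gamma).$$
For each $c\in\Lambda$ there is a multivalued unit $u_c$ on $X^{\an}$ whose monodromy along $\gamma$ is $\langle c,\gamma\rangle$. The function $-\log|u_c|$ has slope $e(c)$ along each edge $e$ and is locally constant off $\Gamma$.

Let $c$ be a cycle. Then $u_c$ has depth zero exactly on $c$. At a point of $c$ of type 2, its reduction is a multiple of $(z-c^+)/(z-c^-)$, where $c^+$ and $c^-$ are the outgoing and incoming directions of $c$. Following $u_c$ along a cycle $\gamma$ which is edge-disjoint from $c$, we find that $\langle c,\gamma\rangle$ has absolute value one and reduction
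\begin{equation}\label{cross}
\prod_{x\in c\cap\gamma}\frac{(\gamma^+-c^+)(\gamma^--c^-)}{(\gamma^+-c^-)(\gamma^--c^+)}.
\end{equation}
In particular, $\langle c,\gamma\rangle$ reduces to $1$ for all $c,\gamma\in\Lambda$ with disjoint supports.

\section{Proof of Proposition \ref{transfer}}

\subsection{The periods of the conjugates}
Write $JS=E^g/H$ with $H\subset E[N]^g$. Since $\mathrm{End}(E)=\Z$, the pull-back of the principal polarization to $E^g$ is given by a symmetric integer matrix $Q$. By Torelli's theorem $S$ is defined over $\bar\Q$. For $\sigma\in\mathrm{Gal}(\bar\Q/F)$, the Jacobian of $S^\sigma$ is $E^g/\sigma H$, with the same matrix $Q$.

Under $\iota$, choose a basis $(P,R)$ of $E[N]$ represented by a primitive $N$-th root of unity $\xi$ and an $N$-th root $t$ of $q$. Then $JS=(\C_p^*)^g/\tilde H$, where
$$\tilde H=\{\xi^xt^y: x,y\in\Z^g,\ xP+yR\in H\}.$$
Thus $JS$ is the quotient of the torus $(\C_p^*)^g/\tilde H_{\mathrm{tors}}$ by the lattice $\Lambda$ of those $y$ which occur, and $S$ becomes a Mumford curve $X$. The polarization sends $y\in\Lambda$ to the character $Qy/N\in\Z^g$, since it does so on $N\Z^g$. Therefore
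\begin{equation}\label{per}
\langle c,\gamma\rangle=\xi^{b(c,\gamma)}\,t^{a(c,\gamma)},
\end{equation}
where $\Lambda$, $a:\Lambda^2\to\Z$ and $b:\Lambda^2\to\Z/N$ depend only on $Q$ and on the coordinates of $H$ in the basis $(P,R)$.

Suppose that $\tau_{\iota'}\circ\sigma=\tau_\iota$. Then $(\sigma P,\sigma R)$ is a basis of the same kind for $\iota'$, and $\sigma H$ has the same coordinates in it. So under $\iota'$ the curve $S^\sigma$ is a Mumford curve whose periods have the form \eqref{per}, with the same $a$ and $b$. Its graph $\Gamma'$ is compatible with $\Gamma$ by Lemma \ref{torelli}.

If $c$ and $\gamma$ have disjoint supports in $\Gamma$, then $a(c,\gamma)=0$ and $\xi^{b(c,\gamma)}$ reduces to $1$. Hence the order of $b(c,\gamma)$ is a power of $p$. If their supports are also disjoint in $\Gamma'$, this order is a power of $p'$ as well, and so $\langle c,\gamma\rangle=1$. This proves the second condition in $(*_\Delta)$.

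By symmetry, it remains to bound the essential valence in $\Gamma$. If $\sigma$ fixes $\tau_\iota$, then $\sigma P=uP$, and the numbers $u$ so obtained form a subgroup $U\leqslant(\Z/N)^*$ of index at most $I$. Thus for each $u\in U$ there is a Mumford curve over $\C_p$ whose graph $\Gamma_u$ is compatible with $\Gamma$, and on which edge-disjoint cycles $c,\gamma$ have period $\langle c,\gamma\rangle^u$.

\subsection{Sums of roots of unity}
We need a variant of the results on vanishing sums in \cite{DZ}.

\begin{claim}\label{mann}
Let $\xi_1,\dots,\xi_m$ be $N$-th roots of unity in a field, and let $\alpha_1,\dots,\alpha_m$ be nonzero elements of it. If $\sum\alpha_i\xi_i^u=0$ for all $u\in U$, then some $\xi_i/\xi_j$ with $i\neq j$ has order bounded in terms of $m$ and $I$.
\end{claim}

\begin{proof}
The group $U$ contains all $e$-th powers, where $e=I!$. For each prime $\ell$, the $e$-th powers have index at most $2e^2$ in $\Z_\ell^*$. By van der Waerden's theorem there is an $\ell_0(m,I)$ such that, for $\ell>\ell_0$, some coset contains an $m$-term progression of integers between $1$ and $\ell_0$. Dividing by its first term, we find a unit $D_\ell$ such that $1+jD_\ell$ is the $e$-th power of a unit for $0\leqslant j<m$. For $\ell\leqslant\ell_0$ the number $D_\ell=\ell^2e$ has this last property. By the Chinese remainder theorem there is a $D$, with $\gcd(D,N)$ bounded, such that $1+jD\in U$ for $0\leqslant j<m$. The Vandermonde determinant of the $\xi_i^D$ must then vanish.
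\end{proof}

\subsection{The essential valence}
Fix a large $m$, and suppose that a vertex $x$ of $\Gamma$ has essential valence large in terms of $m$. Split $x$ into one leaf for each half-edge, and call the leaves coming from non-bridges \emph{terminals}. A component containing a terminal contains at least two. So either many components contain two terminals, or some tree has many terminals as its leaves. Such a tree has a vertex of large valence or a path with many branch points; in the last case we join terminals hanging from consecutive branch points. We obtain one of the following configurations in $\Gamma$.
\begin{enumerate}
\item[(A)] Cycles $c_1,\dots,c_m$, any two of which meet only at $x$. Put $\gamma_i=c_i$.
\item[(B)] Internally disjoint paths $\pi_0,\pi_\infty,\pi_1,\dots,\pi_m$ from $x$ to another vertex. Put $c_i=\pi_i-\pi_0$ and $\gamma_i=\pi_i-\pi_\infty$.
\end{enumerate}
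For $i\neq j$ let $z_{ij}$ be the reduction of $\langle c_i,\gamma_j\rangle$. By \eqref{cross} we have $z_{ij}=f(P_i,P_j)$ for certain points $P_i=(x_i,y_i)\in\bar{\mathbb{F}}_p^2$, where $f((x,y),(x',y'))$ equals
$$\frac{(x'-x)(y'-y)}{(x'-y)(y'-x)}\ \text{ in case (A)},\qquad
\Big(1-\frac{x}{x'}\Big)\Big(1-\frac{y}{y'}\Big)\ \text{ in case (B)}.$$
In case (A) all $2m$ coordinates are distinct. In case (B) we have placed $\pi_0,\pi_\infty$ at $0,\infty$ at both vertices, so the $x_i$ are distinct and nonzero, and so are the $y_i$.

Take any $14$ of the indices, in any order, and call them $1,\dots,14$. The corresponding cycles lie in a subgraph of $\Gamma_u$ with first Betti number at most $15$ and no leaves. This subgraph has at most $84$ half-edges at its branch points, and boundedly many possible shapes. For each shape, \eqref{cross} expresses the $91$ numbers $z_{ij}^u$, $i<j$, as rational functions of bounded degree in at most $84$ variables. Hence a single nonzero polynomial of absolutely bounded degree vanishes at $(z_{ij}^u)$ for all $u\in U$. Claim \ref{mann}, applied to its monomials, gives a relation
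\begin{equation}\label{rel}
\prod_{i<j}f(P_i,P_j)^{n_{ij}}=1,\qquad 0<\max|n_{ij}|\leqslant n_I,
\end{equation}
where $n_I$ depends only on $I$.

Suppose that $m$ can be arbitrarily large for a fixed $I$. By compactness (take an ultraproduct of the fields), there is an infinite set $\mathcal{P}$ of points over some algebraically closed field, with coordinates distinct as above, any $14$ of which satisfy a relation \eqref{rel}. Let $V$ be an irreducible component of positive dimension of the Zariski closure of $\mathcal{P}$. Then $\mathcal{P}\cap V$ is dense in $V$.

For distinct $P_1,\dots,P_{j-1}\in\mathcal{P}\cap V$, no product $\prod_{i<j}f(P_i,\cdot)^{n_i}$ with some $n_i\neq0$ is constant on $V$. Indeed, $f(P_i,\cdot)$ vanishes at $P_i$ without vanishing on $V$, while the other factors are units at $P_i$. We can therefore choose $P_1,\dots,P_{14}$ successively so that none of the finitely many relations \eqref{rel} holds. This contradiction bounds $m$ in terms of $I$, and proves the proposition.

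\section{Proof of Proposition \ref{long}}

In this section, all bounds and implied constants depend only on $\Delta$.

Let $\Gamma_\circ$ be obtained from $\Gamma$ by deleting the bridges and the resulting isolated vertices, and suppressing the vertices of valence two. We keep one vertex on each component which is a circle. The graph $\Gamma_\circ$ has at most $2g$ vertices, at most $3g$ edges, and valence at most $\Delta$. Define $\Gamma'_\circ$ likewise. Let $|c|$ and $|c|'$ be the numbers of edges of a cycle $c$ in these two graphs. Let $\nu$ be the largest number of pairwise edge-disjoint cycles, which is the same for both.

\subsection{Comparison of the two graphs}
The next claim is a quantitative form of Whitney's principle \cite{Wh} that a well-connected graph is determined by its cycles.

\begin{claim}\label{whitney}
There is a set $B$ of $O(\nu)$ vertices of $\Gamma_\circ$ such that $\langle c,\gamma\rangle=1$ whenever the cycle $c$ avoids $B$ and the support of $\gamma$ in $\Gamma$ is disjoint from $c$.
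\end{claim}

\begin{proof}
Call a cycle or a bond \emph{small} if it has at most $\Delta$ edges. Call an edge of $\Gamma_\circ$ or $\Gamma'_\circ$ \emph{regular} if it lies on no small cycle, and every small bond containing it has a side which is a tree. We first show that only $O(\nu)$ edges are irregular. It suffices to treat $\Gamma_\circ$.

Every small cycle meets a maximal edge-disjoint family of small cycles, so only $O(\nu)$ edges lie on small cycles. Next, as long as possible, delete a set of at most $\Delta$ edges which increases the number of components containing a cycle. At most $\Delta\nu$ edges are deleted. Then prune leaves and isolated vertices repeatedly, obtaining a graph $K$ with no vertex of valence less than two. Call a vertex \emph{damaged} if it has lost an edge or has been removed. Outside the circles, a pruned tree with $s$ vertices has at least $s+2$ outgoing half-edges in $\Gamma_\circ$, and all but at most one belong to deleted edges. So there are $O(\nu)$ damaged vertices.

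Let $e$ lie on no small cycle and at distance greater than $\Delta$ from all damaged vertices. Let $\beta\ni e$ be a small bond. Delete the edges of $\beta$ from the component of $K$ containing $e$. Since our process has stopped, one of the two ends of $e$ now lies in a component $Y$ which is a tree. It has at most $\Delta$ outgoing half-edges, and hence fewer than $\Delta$ vertices of valence at least three in $K$. So $Y$ does not reach a damaged vertex, and is a side of $\beta$. Thus $e$ is regular.

A regular edge lies in no bond of size two, so no other edge has the same functional up to sign. Call an edge \emph{good} if its functional belongs to a regular edge in both graphs. Only $O(\nu)$ edges are not good. Let $x'$ be a vertex of $\Gamma'_\circ$ whose edges $f_1,\dots,f_r$ are all good. We show that the corresponding edges of $\Gamma_\circ$ are the edges at one vertex.

The $f_i$ form a bond in $\Gamma'_\circ$. Otherwise $x'$ separates its component, and the edges from $x'$ to one of the pieces form a small bond. The side containing $x'$ contains a cycle, as there are no bridges. So the piece is a tree, and gives a small cycle through $x'$, which is impossible.

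The corresponding edges of $\Gamma_\circ$ therefore form a bond, with a side $Y$ which is a tree. Suppose that $Y$ has more than one vertex. The edges at a leaf of $Y$ are, say, $f_1,\dots,f_s,e$ with $2\leqslant s\leqslant r-2$. Their functionals are minimally dependent, so they give a small bond of $\Gamma'_\circ$, with a side $Y'$ which is a tree. If $x'\notin Y'$, then $f_1$ and $f_2$ lie on a small cycle. If $x'\in Y'$, then the branch of $Y'$ beginning with $f_r$ has at least two outgoing edges, whereas only $e$ is available. Both cases are impossible.

Let $B$ be the set of vertices of $\Gamma_\circ$ not matched in this way with a vertex of $\Gamma'_\circ$. All but $O(\nu)$ edges have both ends matched, so $|B|=O(\nu)$. If $c$ avoids $B$, the edges meeting $c$ have the same nonzero functionals in both graphs. A class disjoint from $c$ in $\Gamma$ is then disjoint from $c$ in $\Gamma'$, and $(*_\Delta)$ applies.
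\end{proof}

\subsection{A short cycle}
Let $c$ be a cycle and $W$ a component of $X^{\an}\setminus c$ on which $u_c$ is single-valued. By (D1) we may normalize $u_c$ so that $u_c-1$ maps $W$ to the open unit disc. Each end of $W$ has multiplicity one, since the reductions of $u_c$ along $c$ have degree one. So this map is finite, of degree equal to the number of ends, which is at most $\Delta|c|$. As in \cite{DG}, a map of small degree to a tree yields small separators.

\begin{claim}\label{cycle}
If $g$ is large, there are a cycle $c$ with $|c|$ bounded and a bounded set $T$ of edges outside $c$, such that $\langle c,\gamma\rangle=1$ for every $\gamma$ which is disjoint from $c$ in $\Gamma$ and uses no edge of $T$.
\end{claim}

\begin{proof}
Choose $\epsilon>0$ such that $\nu<\epsilon g$ implies $\Delta|B|\leqslant g/4$.

If $\nu\geqslant\epsilon g$, some cycle has $|c|+|c|'\leqslant6/\epsilon$. For each edge of $\Gamma'_\circ$ which meets $c$ without lying in it, put in $T$ an edge of $\Gamma$ with the same functional. Then $(*_\Delta)$ gives the claim.

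Suppose that $\nu<\epsilon g$. Deleting a vertex or an edge lowers the first Betti number by at most $\Delta$, so that of $\Gamma_\circ\setminus B$ is at least $3g/4$. Let $c$ be a shortest cycle of $\Gamma_\circ\setminus B$, and put $L=|c|$. By Claim \ref{whitney} we may take $T=\emptyset$, and we only have to bound $L$. By the Moore bound \cite{AHL}, a graph with $s$ vertices and first Betti number at least $s/4$ has a cycle of length $O(\ln(s+1))$. In particular $\Delta L\leqslant g/8$ for large $g$.

The functions $u_c-1$ map $\Gamma\setminus c$ to a forest, with fibres of at most $\Delta L$ points. Put $M=16\Delta^2L$. Working from the leaves, we can remove at most $2g/M$ points from the forest so that at most $M$ vertices of $\Gamma_\circ$ lie over each remaining piece. Delete from $\Gamma_\circ\setminus B$ the cycle $c$, and the vertices or open edges containing the preimages of these points. The first Betti number of what remains is at least
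$$3g/4-\Delta L-\Delta\cdot\Delta L\cdot2g/M\geqslant g/2.$$
So some component has $s\leqslant M$ vertices and first Betti number at least $s/4$. Hence $L=O(\ln(16\Delta^2L+1))$, and $L$ is bounded.
\end{proof}

\subsection{A function of bounded degree}
Take $c$ and $T$ as in Claim \ref{cycle}, and let $\rho$ be the depth of $u_c$. Choose points $y_1,\dots,y_k$ of type 3, one on each edge of $T$, such that $\rho(y_1)<\dots<\rho(y_k)$ and $\rho$ is linear near $y_j$, with slope $\pm m_j$. On each component $W$ of $X^{\an}\setminus(c\cup\{y_1,\dots,y_k\})$ we obtain, as before, a function $\varphi=u_c-1$ with values in the open unit disc.

Along an end of $W$ leading to $y_j$, the function $\varphi$ tends to the point given by a disc of radius $p^{-\rho(y_j)}$. By the argument principle, for $|z|<1$ the number of solutions of $\varphi=z$ in $W$ is at most
\begin{equation}\label{count}
\Delta|c|+\textstyle\sum m_j,
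\end{equation}
where the sum is over the ends along which $\rho$ decreases and whose discs contain $z$.

The annulus adjacent to $y_j$ on the side of smaller depth is mapped onto an annulus with degree $m_j$. Choose $z$ in this image and outside all those discs above whose radius is at most $p^{-\rho(y_j)}$. Then \eqref{count} gives $m_j\leqslant\Delta|c|+\sum_{i<j}m_i$. It follows that $\varphi$ takes each value at most $2^k\Delta|c|$ times on $W$. Let $d_0$ be a bound for this number, and assume that $p>d_0$.

We can now bound the number of bridges at a vertex $x$. Call such a bridge \emph{free} if the component of $X^{\an}\setminus\{x\}$ containing it meets neither $c$ nor any $y_j$. At most $k+1$ bridges at $x$ are not free. For a free bridge, $\varphi$ maps this component finitely onto a disc, with degree equal to the multiplicity of the bridge at $x$. The component contains a cycle, so this multiplicity is at least two. Hence there are no free bridges at points of $c$. Elsewhere there are at most $2d_0$ at each vertex, since the reduction of $\varphi$ is separable of degree at most $d_0$.

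Thus $\Gamma$ has bounded valence, $c$ contains boundedly many vertices, and boundedly many components $W$ meet $\Gamma$. So one of them contains a number of vertices which tends to infinity with $g$. We fix this $W$.

\subsection{The strip}
Let $Z$ be the bounded set of limits of $\varphi$ along the ends of $W$. Consider the tree spanned by $Z$ and the images of the vertices of $\Gamma$ in $W$. Its \emph{nodes} are these images and its branch points. It lies in the closure of $\varphi(\Gamma\cap W)$, so its valence is bounded, and the number of its nodes tends to infinity with $g$. Hence it contains a segment with many nodes. Subdivide this segment at the projections of the points of $Z$. After a M\"obius transformation we obtain an open annulus $A$, disjoint from $Z$, with many nodes on its skeleton.

The map $\varphi^{-1}(A)\to A$ is finite, and its at most $d_0$ components are strips of degree at most $d_0$. It remains to see that each of these nodes gives an active level of one of them.

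Let $x$ be a point of type 2 on the spine. The multiplicities of the directions at $x$ along which the level increases add up to $m_x$, and so do those along which it decreases. Since $p>d_0$, the Riemann--Hurwitz formula gives
$$\textstyle\sum(m-1)=(\text{valence of the spine at }x)-2,$$
where the sum is over the multiplicities $m$ of the remaining directions. So at an inactive level every side component has one end, of multiplicity one. It is then an open disc attached to the spine, and does not meet $\Gamma$. Consequently there is no vertex of $\Gamma$ at an inactive level. But there is one at the level of each node. This proves the proposition.

\section{Proof of Proposition \ref{short}}

We argue by induction on $d$, starting with $n(1)=1$. Let $\varphi:W\to A$ be a strip of degree $d$, with $2\leqslant d<p$. The plan is to build from a cycle of $W$ a multivalued unit of norm one. The slope of its depth will be positive and bounded, and yet will drop too many times.

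\subsection{Blocks}
Put $n=2d\,n(d-1)$. For an open interval $J$ of levels, let $W_J$ be the part of $W$ with level in $J$. If $J$ contains at least $n$ active levels, then:
\begin{enumerate}
\item[(B1)] $W_J$ is connected;
\item[(B2)] $\varphi$ has no $m$-th root on $W_J$ for any $m\geqslant2$.
\end{enumerate}
Otherwise a component of $W_J$, or the root, would give a strip of smaller degree with at least $n(d-1)$ active levels. A \emph{block} is an open interval with inactive rational endpoints which contains exactly $n$ active levels.

In each side component with at least two ends, choose a tree joining its ends. Let $\Sigma$ be the union of the spine and these trees, and put $\Sigma_J=\Sigma\cap W_J$. For a block $J$, the graph $\Sigma_J$ is connected by (B1). It has at most $2d$ ends and at least $2d$ branch points, so it contains a cycle.

At each level there are at most $d$ points of the spine, each of valence at most $2d$ in the spine, and each tree has at most $d$ ends. There are at most $d-1+d\Delta$ trees at this level. Indeed, adding them one at a time, at most $d-1$ join points not already joined, and each of the others has an end on a cycle of $\Gamma$. It follows that, for a union $J$ of $M$ consecutive blocks, $H_1(\Sigma_J)$ has rank at most $\beta M$, where $\beta$ depends only on $d$ and $\Delta$.

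Put
$$k=6\beta\Delta,\qquad h=n(2k+3),\qquad b=d^{\,h},$$
and fix an even $M$ with $M/2>2k+3+d!\,(1+hb)$. A \emph{window} is a union of $M$ consecutive blocks, together with their common endpoints. We shall show that there cannot be $2db+3$ consecutive windows. This bounds the number of active levels.

Suppose that there are. Let $J_0$ be a shortest one, and let $\lambda$ be its length. Replacing $\varphi$ by $1/\varphi$ if necessary, we may assume that
\begin{equation}\label{room}
\text{the levels of $W$ extend more than $db\lambda$ beyond the end of $J_0$.}
\end{equation}

\subsection{The choice of a cycle}
Choose a cycle of $\Sigma$ in each of the first $M/2$ blocks of $J_0$. These cycles are edge-disjoint. By \S\ref{graphs}, the edges of $\Gamma'$ whose functionals do not vanish on $H_1(\Sigma_{J_0})$ form a subgraph $\Sigma'$ with the same homology. It has at most $6\beta M$ half-edges at its branch points, and each branch point lies on at most $\Delta/2$ of our cycles. So one of them, say $c$, meets at most $k$ further edges of $\Sigma'$.

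For each of these edges, \emph{mark} an interior point of an edge of $\Gamma$ with the same functional. That edge lies in $\Sigma_{J_0}$, and we may choose the point inside a block. By $(*_\Delta)$,
\begin{equation}\label{triv}
\langle c,\gamma\rangle=1\ \text{ for every cycle $\gamma\subset\Sigma_{J_0}$ avoiding $c$ and the marked points.}
\end{equation}

Let $\mathrm{N}$ denote the norm along $\varphi$. The slopes of $-\log|\mathrm{N}(u_c)|$ are given by the push-forward of $c$ to $A$. This is zero, because $A$ is a tree. So $\mathrm{N}(u_c)$ is single-valued of constant absolute value. Consider on $W$ the multivalued unit
$$v=u_c^{\,d}/\varphi^*\mathrm{N}(u_c).$$
Its norm is constant, its monodromy along $\gamma$ is $\langle c,\gamma\rangle^d$, and its depth is zero exactly on $c$.

Let $D(r)$ be the minimum of $\rho_v$ over the points of the spine of level $r$. Let $r_0$ be the largest level of a point of $c$. Then $D(r_0)=0$, and $D(r)>0$ for $r>r_0$. From now on we only consider levels $r\geqslant r_0$.

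The function $D$ is continuous and piecewise linear. Along an edge $e$ of the spine the level varies with speed $m_e\leqslant d$, the multiplicity of $\varphi$. So by (D3) the slopes of $D$ are multiples of $1/d!$, of absolute value at least $1/d$. At a point of $c$ on the spine at level $r_0$, the reduction of $v$ is a multiple of the $d$-th power of $(z-c^+)/(z-c^-)$. As $p\nmid d$, it is unramified in the directions of increasing level. Hence the initial slope of $D$ is at most $1$.

By (D2), $D$ has no local minimum beyond $r_0$. So it increases up to some level $r_1$, which may be the end of the strip, and decreases afterwards. For $r\in(r_0,r_1)$, write $s^-$ and $s^+$ for the left and right slopes of $D$ at $r$.

\subsection{The slopes of $D$}

\begin{claim}\label{grow}
We have $s^+\leqslant ds^-$. If $r$ is inactive, then $s^+\leqslant s^-$.
\end{claim}

\begin{proof}
We may assume that $r$ is rational, since otherwise $D$ is a minimum of linear functions near $r$. Let $x$ be a point of the spine of level $r$ with $\rho_v(x)=D(r)$, and let $w$ be as in (D3). By (D2), $w$ has no pole in the direction of a side component. Since $D$ increases, it has no pole in a direction of increasing level. Along an edge $e$ of decreasing level, the order of its pole is at most $m_es^-$, because $\rho_v\geqslant D$. So $\deg w\leqslant m_xs^-$. Along an edge $e$ of increasing level we obtain $s^+\leqslant(\deg w)/m_e\leqslant m_xs^-/m_e$. If $r$ is inactive, then $m_e=m_x$.
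\end{proof}

Call a block $J$ \emph{clean} if both $J$ and the next block $J'$ lie in $J_0\cap(r_0,r_1)$ and contain no level of a marked point.

\begin{claim}\label{drop}
On a clean block, $D$ is concave and is not linear.
\end{claim}

\begin{proof}
By \eqref{triv} and (D1), $v$ has a single-valued branch with $|v-1|<1$ near the part of $\Sigma$ over the two blocks. Its norm along the skeleton is constant. As $p\nmid d$, we may normalize it to be $1$.

Fix $r\in J$ and put $R=p^{-D(r)}$. The part of $\Sigma$ from level $r$ to the end of $J'$ is connected, since $\Sigma_{J'}$ is connected and every point of the spine is joined to it by a path of increasing level. On this part $\rho_v\geqslant D(r)$. So its image under $v$ lies in one closed disc of radius $R$, with centre $\alpha$ say. Taking norms gives $|\alpha^d-1|\leqslant R$, and so $|\alpha-1|\leqslant R$. Therefore
\begin{equation}\label{sup}
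\max\{|v-1|(x):x\text{ on the spine at level }r\}=p^{-D(r)}\qquad(r\in J).
\end{equation}

Let $r$ be rational and choose $t$ with $|t|=R$. For $x$ on the spine at level $r$, let $w_x$ be the reduction of $(v-1)/t$. Suppose that $w_x\neq0$. As in Claim \ref{grow}, its poles lie along the edges $e$ of decreasing level, with orders at most $m_es^-$. By \eqref{sup}, it vanishes to order at least $m_es^+$ along each edge $e$ of increasing level. Thus
\begin{equation}\label{deg}
m_xs^+\leqslant\deg w_x\leqslant m_xs^-,
\end{equation}
which proves concavity.

Suppose that $D$ is linear on $J$, with slope $s=l/m>0$ in lowest terms. Then equality holds in \eqref{deg}. So, whenever $w_x\neq0$,
\begin{equation}\label{div}
\mathrm{div}(w_x)=s\cdot\mathrm{div}(\bar\varphi_x),
\end{equation}
where $\bar\varphi_x$ is the reduction of $\varphi$ divided by a constant of absolute value $p^{-r}$. In particular $m$ divides a multiplicity of $\varphi$, so $m\leqslant d<p$.

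Consider the nonempty closed subset of $\Sigma_J$ on which $|v-1|=p^{-D}$. By \eqref{div} it is open along the spine. By (D2), $v$ maps the interior of each side tree into an open disc of radius $R$, and by \eqref{div} a nonzero $w_x$ does not vanish in the direction of the tree. So the subset contains every side tree which it meets. By connectedness it is all of $\Sigma_J$.

It follows that $(v-1)^m/\varphi^{\,l}$ has constant absolute value on $\Sigma_J$, and constant reduction at every point of type 2. By connectedness again, there is a constant $\kappa$ such that
$$(v-1)^m=\kappa\,\varphi^{\,l}(1+f),\qquad |f|<1\ \text{ near }\Sigma_J.$$

If $m=1$, then at a given level $w_x=\kappa'\bar\varphi_x^{\,l}$ for all $x$, with the same $\kappa'\neq0$. The sum of the traces of the $w_x$ along $\varphi$ is then $d\kappa'T^l\neq0$. But this sum vanishes, because $\mathrm{N}(v)=1$.

If $m\geqslant2$, then $1+f$ has an $m$-th root, and so $\varphi$ has an $m$-th root near $\Sigma_J$. On each side component $\varphi$ takes its values in one residue class, and so has $m$ analytic $m$-th roots there. One of them agrees with the given root at all the ends, since these are joined by a tree of $\Sigma$. The root therefore extends to $W_J$, contradicting (B2).
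\end{proof}

\subsection{End of the proof}
At most $2k+3$ of the blocks meeting $J_0\cap(r_0,r_1)$ fail to be clean. By Claims \ref{grow} and \ref{drop}, the slope of $D$ on this interval increases at no more than $h$ levels, each time by a factor of at most $d$. So it never exceeds $b$.

If $r_1\in J_0$, then $D(r_1)\leqslant b\lambda$, and beyond $r_1$ the slope is at most $-1/d$. By \eqref{room}, $D$ would reach zero, which is impossible.

So the slope is positive from $r_0$ to the end of $J_0$. It starts at a value at most $1$ and its increases add up to at most $hb$. Hence its decreases add up to at most $1+hb$. On the other hand, there are more than $d!\,(1+hb)$ clean blocks, and by Claim \ref{drop} the slope decreases by at least $1/d!$ in each of them. This contradiction proves the proposition, and with it Theorem \ref{local}.

\section{Proof of Theorems \ref{main} and \ref{general} and Corollary \ref{dens}}

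The group $\mathrm{GL}(2,\hat\Z)$ acts transitively on the surjections $E_{\mathrm{tors}}\to\Q/\Z$. If $E$ has index at most $I$, the Galois group therefore has at most $I$ orbits on them. Let $\Delta$ be given by Proposition \ref{transfer}, and put $C(I)=C'(\Delta)$. Under the hypothesis of Theorem \ref{general}, two of the primes give conjugate surjections. Proposition \ref{transfer} and Theorem \ref{local} then show that $g\leqslant C(I)$.

For a Serre curve the Galois image has index two, and so is normal. The stabilizer of a surjection contains an elementary matrix and matrices of every determinant, so it lies in no proper open normal subgroup. Hence there is only one Galois orbit. Proposition \ref{transfer} applies to any two primes in the denominator of $j(E)$, and we take $p$ to be one greater than $C=C(2)$. This proves Theorem \ref{main}.

Finally, Serre curves have density one among the elliptic curves $y^2=x^3+Ax+B$ over $\Q$, by Jones \cite{Jo}. For a prime $\ell\geqslant5$, exactly $\ell-1$ of the $\ell^2$ classes of $(A,B)$ modulo $\ell$ satisfy $4A^3+27B^2\equiv0$ and $A\not\equiv0$. For these, $\ell$ divides the denominator of $j$. These conditions are independent and $\sum(\ell-1)/\ell^2$ diverges, so the denominator has two prime factors greater than $C$ for a set of curves of density one. The curve $y^2+xy=x^3+\ell$ is a Serre curve for every large prime $\ell$, by Daniels \cite{Da}, and its $j$-invariant is $-1/(\ell(432\ell+1))$. This proves Corollary \ref{dens}.

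\end{document}
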